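\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\bM}{\mathbb M}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\err}{err}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ang}{\langle}{\rangle}

\title{Vanishing first cohomology and rapid decay\\ for group von Neumann algebras}
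\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that rapid decay is a von Neumann algebraic invariant of groups with Property (T). More generally, if $G$ has Property (T) and $L(G)$ embeds into an amplification of $L(H)$ for some group $H$ with rapid decay, then $G$ has rapid decay. As an application, the von Neumann algebra of a lattice in $\SL_3(\bR)$, $\SL_3(\bC)$, $\SL_3(\bH)$ or $E_{6(-26)}$ remembers whether the lattice is cocompact. The proof rests on a characterization of Property (T) by error correction. Each group element can be computed from noisy copies of the generators by a universal non-commutative polynomial, whose degree is polynomial in the word length, with an error that does not depend on the word length.
\end{abstract}

\section{Introduction}

The von Neumann algebra $L(G)$ of a countable group $G$ is the weak closure of $\bC[G]$ in the left regular representation $\lambda$. It carries a canonical trace $\tau$, but no canonical notion of length. An isomorphism $L(G)\cong L(H)$ may send a generator of $G$ to an element whose Fourier coefficients over $H$ decay very slowly. For this reason it is hard to decide whether $L(G)$ remembers a property of $G$ that is defined through words and relations.

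Vanishing of first cohomology has proved to be one way around this difficulty. Extending work of Jung \cite{Jung}, Shlyakhtenko showed that a finitely presented sofic group with vanishing first $\ell^2$-Betti number has a strongly $1$-bounded von Neumann algebra \cite{Shl21}. Hayes, Jekel and Kunnawalkam Elayavalli reproved this by iterating a Taylor expansion of the relations over finer and finer scales \cite{HJKE}, and they obtained the same conclusion for groups with Property (T) \cite{HJKE-T}. The isomorphism of the free group factors \cite{OpenAI} shows how much can be lost when cohomology is present. The vanishing of the first $\ell^2$-Betti number does survive among finitely presented sofic groups \cite{Shl26}.

In this paper we show that if the first cohomology of $G$ vanishes in all unitary representations, then $L(G)$ remembers a quantitative property of the word length. Let $B_n$ be the ball of radius $n$ in a finitely generated group $G$, and put
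\[
\rho_G(n)=\sup\{\norm{\lambda(f)} : f \text{ is supported in } B_n,\ \norm{f}_2=1\}.
\]
The group has \emph{rapid decay} if $\rho_G$ is bounded by a polynomial. Haagerup discovered this property for free groups \cite{Haagerup}, and Jolissaint studied it in general \cite{Jolissaint}. It holds for hyperbolic groups and many other groups of non-positive curvature; see the survey \cite{ChatterjiSurvey}.

Rapid decay is not an invariant of $L(G)$ in general. If $B$ is a finitely generated amenable group of exponential growth, then $L(B*B)\cong L(\bF_2)$ by \cite{Dykema}, and $B*B$ does not have rapid decay. Our main result says that Property (T) rules this out. By an amplification of $L(H)$ we mean a nonzero corner $p\bM_m(L(H))p$ with its normalized trace. All embeddings and isomorphisms are trace-preserving.

\begin{thm}\label{thm:RD}
Let $G$ be a group with Property (T). There is $\kappa=\kappa(G)<\infty$ with the following property. If $H$ is a finitely generated group and $L(G)$ embeds into an amplification of $L(H)$, then for some constant $C$,
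\[
\rho_G(n)\le C\,\rho_H(Cn^{\kappa})^2\qquad\text{for all } n\ge 1.
\]
In particular, if $H$ has rapid decay, then so does $G$.
\end{thm}

Property (T) of an ICC group is a property of its factor \cite{ConnesJones}. Hence, if $H$ is an ICC group with Property (T) and rapid decay, then every group $G$ with $L(G)\cong L(H)$ has both properties.

Theorem \ref{thm:RD} applies to Connes' rigidity conjecture, which predicted that an ICC group with Property (T) is determined by its factor. This is true for certain wreath-like products \cite{CIOS} and false in general (see \cite{Zhou}), but the motivating case is that of lattices in higher rank Lie groups. The classical way to separate lattices, due to Cowling and Haagerup \cite{CH}, uses an invariant of the ambient Lie group. Rapid decay can separate two lattices in the \emph{same} group. Valette conjectured that all cocompact lattices in semisimple Lie groups have rapid decay. Following \cite{RRS}, this was proved for $\SL_3(\bR)$ and $\SL_3(\bC)$ by Lafforgue \cite{Lafforgue}, and for $\SL_3(\bH)$ and $E_{6(-26)}$ by Chatterji \cite{Chatterji}.

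\begin{cor}\label{cor:lattices}
Let $\Gamma$ be a non-cocompact lattice in a connected simple Lie group with finite center and real rank at least $2$. Then $L(\Gamma)$ does not embed into an amplification of $L(H)$ for any finitely generated group $H$ with rapid decay.

In particular, if two lattices in $\SL_3(\bR)$, $\SL_3(\bC)$, $\SL_3(\bH)$ or $E_{6(-26)}$ have isomorphic von Neumann algebras, then either both are cocompact or neither is.
\end{cor}

We deduce Theorem \ref{thm:RD} from a statement about non-commutative polynomials. Fix a finite generating set $S_0$ of $G$, and let $S=S_0\sqcup S_0^{-1}$, where the inverses are formal. We denote a letter $s\in S$ and its image in $G$ by the same symbol, and we write $|g|$ for the word length. Let $A=\bC\ang{t_s:s\in S}$, with the involution $t_s^*=t_{s^{-1}}$.

In this paper, a \emph{bimodule} is a Hilbert space $\cH$ with two commuting actions: a unital left $*$-representation of $A$ in which each $t_s$ is a contraction, and a unitary right action of $G$. The $t_s$ are not required to satisfy any relation. The norm of a matrix over $A$ is its largest norm in such representations.

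\begin{thm}\label{thm:correction}
A finitely generated group $G$ has Property (T) if and only if there are constants $C,\kappa$ and polynomials $p_g\in A$, for $g\in G$, such that $\norm{p_g}\le1$, $\deg p_g\le C|g|^\kappa$, and
\begin{equation}\label{eq:main}
\norm{p_g\xi-\xi g}\le C\max_{s\in S}\norm{t_s\xi-\xi s}
\end{equation}
for every bimodule $\cH$, every $\xi\in\cH$ and every $g\in G$.
\end{thm}

For example, let $u$ be a homomorphism from $G$ to the unitary group of a tracial von Neumann algebra $M$, and let $y_s\in M$ be contractions with $y_s^*=y_{s^{-1}}$. Taking $\cH=L^2(M)$ and $\xi=1$ gives
\begin{equation}\label{eq:tracial}
\norm{p_g(y)-u_g}_2\le C\max_{s\in S}\norm{y_s-u_s}_2\qquad\text{for all } g\in G.
\end{equation}
If we simply multiplied the $y_s$ along a word for $g$, then the error could grow linearly in $|g|$. The polynomials $p_g$ correct the errors along the way, and they do not depend on $M$, $u$ or $y$.

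The proof of Theorem \ref{thm:correction} is an iteration over scales, in the spirit of \cite{Jung,HJKE}. In \cite{HJKE}, the remainder in the Taylor expansion of the relations is only small in $\norm{\cdot}_1$, because $y-u$ may be large on a projection of small trace. There it is enough to count such errors. Here they have to be removed, and linearization is of no use for that. We remove them by a second application of Property (T), to a cocycle that comes from the modular theory of a weight.

This step has several antecedents. One is the use of Property (T) in the basic construction to pass from approximate to exact containment \cite{ConnesJones,Popa}. Two of our lemmas are versions for weights of known facts about vectors, namely the Araki--Yamagami inequality \cite{AY} and Uhlmann's theorem on purifications \cite{Uhlmann}. A related self-improvement phenomenon for sofic approximations was found by Kun \cite{Kun}.

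Our results do not settle Connes' conjecture for lattices. They also leave open the question raised in \cite{Shl26} about higher $\ell^2$-Betti numbers. The exponent $\kappa$ comes from a compactness argument, and we have no estimate for it.

\section{Background}\label{sec:background}

Inner products are linear in the first variable.

\subsection{Property (T) and cocycles}

Let $\pi$ be an orthogonal representation of $G$ on a real Hilbert space. A \emph{cocycle} is a map $c$ from $G$ to this space with $c(gh)=c(g)+\pi(g)c(h)$. A countable group with Property (T) is finitely generated, and we use Property (T) through the following theorem.

\begin{thm}[{Delorme; see \cite[Section 2.12]{BHV}}]\label{thm:Delorme}
If $G$ has Property (T), then every cocycle has the form $c(g)=\zeta-\pi(g)\zeta$ for some vector $\zeta$.
\end{thm}

\subsection{Weights and modular theory}\label{subsec:weights}

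We recall some standard facts from \cite[Chapters VI--VIII]{Takesaki}. Let $\omega$ be a faithful normal semifinite weight on a von Neumann algebra $N$. Put $\fn_\omega=\{x:\omega(x^*x)<\infty\}$ and $\fm_\omega=\Span\fn_\omega^*\fn_\omega$. Then $\omega$ extends to a linear functional on $\fm_\omega$. The GNS map $\Lambda_\omega\colon\fn_\omega\to L^2(N)$ satisfies $\ang{\Lambda_\omega(y),\Lambda_\omega(x)}=\omega(x^*y)$, and its graph is closed for the $\sigma$-weak topology on $N$ and the weak topology on $L^2(N)$.

Let $\Delta$, $J$ and $\sigma_t$ be the modular operator, conjugation and group. Thus
\[
\Delta^{1/2}\Lambda_\omega(x)=J\Lambda_\omega(x^*)\qquad(x\in\fn_\omega\cap\fn_\omega^*).
\]
The right action of $N$ on $L^2(N)$ is $\zeta\cdot x=Jx^*J\zeta$.

The \emph{Tomita algebra} $\cT\subseteq\fn_\omega\cap\fn_\omega^*$ is a $*$-algebra of entire elements for $\sigma$, invariant under all $\sigma_z$, $z\in\bC$. For $c\in\cT$ and $x\in\fn_\omega\cap\fn_\omega^*$ we have
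\begin{equation}\label{eq:Tomita}
\Lambda_\omega(\sigma_z(c))=\Delta^{iz}\Lambda_\omega(c),\qquad
J\Lambda_\omega(c)=\Lambda_\omega(\sigma_{-i/2}(c^*)),\qquad
\omega(xc)=\omega(\sigma_i(c)x).
\end{equation}
Every $x\in\fn_\omega$ is the strong limit of a bounded net $c_j\in\cT$ with $\Lambda_\omega(c_j)\to\Lambda_\omega(x)$.

\section{Proof of Theorem \ref{thm:correction}}\label{sec:proof}

Until the last paragraph of this section, $G$ has Property (T).

\subsection{Sketch of the proof}

For a vector $\xi$ in a bimodule $\cH$, put
\[
\err(\xi)=\Bigl(\sum_{s\in S}\norm{t_s\xi-\xi s}^2\Bigr)^{1/2}.
\]
We will find fixed matrices $P_s\in\bM_n(A)$ with the following property. If $t_s$ is replaced by $P_s$, and $\xi$ by a suitable nearby vector in $\cH^n$, then the error is halved. After $k$ steps, the error has decreased by $2^k$ and the degree has grown by $D^k$, for a constant $D$. We can then afford to multiply out a word of length $2^k$.

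The same $P_s$ must work no matter how small the error is compared with $\norm{\xi}$. We therefore forget $\xi$ and keep only the tuple $v_s=t_s\xi-\xi s$, normalized to have norm $1$. Arbitrary normalized tuples in arbitrary bimodules are parametrized by a compact convex set of states. So it is enough to correct one tuple $v$ at a time, with no control on the degree. The price is that $v$ may only come from a ``vector of infinite norm.''

The bimodule splits into a part on which the $t_s$ satisfy the relations of $G$, and its complement. On the first part the problem is linear, and Theorem \ref{thm:Delorme} solves it (\S\ref{subsec:flat}). On the second part, the vector of infinite norm defines a weight on the commutant of $A$. Theorem \ref{thm:Delorme}, applied to the square root of this weight, gives a perturbation of finite norm that makes the weight $G$-invariant (\S\ref{subsec:invariant}). Two vectors that define the same weight on the commutant differ by an operator that can be approximated from $A$, and this produces the correction (\S\ref{subsec:density}).

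\subsection{Non-commutative derivatives and formal vectors}

Let $q\colon A\to\bC[G]$ be the $*$-homomorphism with $q(t_s)=s$, and let $I=\ker q$. The algebra $\cC_0=A\otimes\bC[G]^{\mathrm{op}}$ acts on every bimodule. Define $\partial_s\colon A\to\cC_0$ by
\[
\partial_s(t_{s_1}\cdots t_{s_k})=\sum_{j:\,s_j=s}t_{s_1}\cdots t_{s_{j-1}}\otimes(s_{j+1}\cdots s_k)^{\mathrm{op}}.
\]
This is Voiculescu's free difference quotient followed by $\mathrm{id}\otimes q$. For any tuple $v=(v_s)_{s\in S}$ in a bimodule, put $\partial_va=\sum_s(\partial_sa)v_s$. Then $\partial_v$ is the unique linear map with
\[
\partial_vt_s=v_s,\qquad\partial_v(ab)=a\,\partial_vb+(\partial_va)\,q(b).
\]
If $v_s=t_s\xi-\xi s$, then $\partial_va=a\xi-\xi q(a)$, which equals $a\xi$ when $a\in I$. This suggests the following notation for a general tuple.

Let $\cH$ be a bimodule and $\cK=\cH\oplus\cH\oplus\cdots$. We identify $\cH$ with the first summand. Let $\cB=\bigcup_n\bM_n(I)$, a $*$-algebra acting on $\cK$, and let $\cB^2$ be the span of the products of two elements of $\cB$. For $v\in\cK^S$ and $a\in\cB$, define a vector $a\xi_v\in\cK$ by
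\[
(a\xi_v)_i=\sum_j(\partial_va_{ij})_j.
\]
The symbol $\xi_v$ itself is formal. The Leibniz rule gives, for $a,b\in\cB$,
\begin{equation}\label{eq:formal}
(ba)\xi_v=b(a\xi_v),\qquad(at_s)\xi_v=av_s+(a\xi_v)s.
\end{equation}
For $\theta\in\cK$, put $v^\theta_s=v_s+t_s\theta-\theta s$. Then $\partial_{v^\theta}a=\partial_va+a\theta-\theta q(a)$ for $a\in A$, so
\[
a\xi_{v^\theta}=a\xi_v+a\theta\qquad(a\in\cB).
\]

Our first goal is the following result, whose proof ends in \S\ref{subsec:density}.

\begin{prop}\label{prop:one}
Let $\cH$ be a separable bimodule, $v\in\cH^S$ and $\delta>0$. There are $\theta\in\cK$ and $a_s\in\cB$, with $a_s^*=a_{s^{-1}}$, such that
\[
\norm{v^\theta_s+a_s\xi_{v^\theta}}<\delta\qquad\text{for all } s\in S.
\]
\end{prop}

\subsection{The part where the relations hold}\label{subsec:flat}

\begin{lemm}\label{lemm:flat}
Suppose that $I\cH=0$, and let $v\in\cH^S$. There is $\theta\in\cH$ such that for every $\delta>0$ there are $a_s\in I$, with $a_s^*=a_{s^{-1}}$, satisfying $\norm{v_s^\theta+a_s\xi_{v^\theta}}<\delta$ for all $s\in S$.
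\end{lemm}

\begin{proof}
The left action factors through a unitary representation of $G$, and $\partial_v$ vanishes on $I^2$. Put $z_s=\frac12t_s(3-t_s^*t_s)$. Then $z_s^*=z_{s^{-1}}$ and $z_s-t_s\in I$. With $d=1-t_s^*t_s\in I$, we have $z_s^*z_s=(1-d)(1+d/2)^2\in1+I^2$. Hence $s\mapsto z_s$ extends to a homomorphism $w\mapsto z_w$ from the free group $F$ on $S_0$ to the unitary group of $A/I^2$.

Let $F$ act on both sides of $\cH$ through $G$, and put $c(w)=(\partial_vz_w)w^{-1}$. Then
\[
c(ww')=c(w)+wc(w')w^{-1}.
\]
Let $R=\ker(F\to G)$, and let $V$ be the closed \emph{real} span of $c(R)$. For $r\in R$ we have $c(wrw^{-1})=wc(r)w^{-1}$, so $V$ is invariant under conjugation. The projection of $c$ onto the real orthogonal complement of $V$ vanishes on $R$, so it is a cocycle on $G$. By Theorem \ref{thm:Delorme}, there is $\theta\in\cH$ with
\[
c(s)+s\theta s^{-1}-\theta\in V\qquad(s\in S_0).
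\]

Fix $s\in S_0$. Since $\partial_v(z_r-1)=c(r)$ for $r\in R$, there is $b_s\in I$, congruent modulo $I^2$ to a real linear combination of the elements $z_r-1$, such that
\[
\norm{c(s)+s\theta s^{-1}-\theta+\partial_vb_s}<\delta.
\]
Put $P_s=(1+b_s)z_s$, $a_s=P_s-t_s\in I$ and $a_{s^{-1}}=a_s^*$. Then
\[
v_s^\theta+a_s\xi_{v^\theta}=\partial_{v^\theta}P_s=\bigl(c(s)+\partial_vb_s+s\theta s^{-1}-\theta\bigr)s,
\]
which has norm less than $\delta$. Unitarity of the $z_r$ gives $b_s+b_s^*\in I^2$, so $P_s^*P_s\in1+I^2$. Applying $\partial_{v^\theta}$, we get $s^{-1}\partial_{v^\theta}P_s+(\partial_{v^\theta}P_s^*)s=0$. Thus the same bound holds for $s^{-1}$.
\end{proof}

\subsection{Finding an invariant weight}\label{subsec:invariant}

The next lemma says, informally, that if a unitary $u$ almost commutes with a weight $\omega$, then $u\omega^{1/2}-\omega^{1/2}u$ is a vector in $L^2(N)$, although $\omega^{1/2}$ need not be one.

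\begin{lemm}\label{lemm:sqrt}
Let $\omega$ be a faithful normal semifinite weight on $N$, and let $u\in N$ be a unitary with $\fn_\omega u=\fn_\omega$. Suppose that for some constant $C$,
\begin{align}
\norm{\Lambda_\omega(xu)}&\le\norm{\Lambda_\omega(x)}+C\norm{x}&&(x\in\fn_\omega),\label{eq:hyp1}\\
|\omega(mu)-\omega(um)|&\le C\bigl(\norm{\Lambda_\omega(m)}+\norm{\Lambda_\omega(m^*)}\bigr)&&(m\in\fm_\omega).\label{eq:hyp2}
\end{align}
Then there is $b\in L^2(N)$ such that $\Lambda_\omega(xu)=\Lambda_\omega(x)\cdot u+xb$ for all $x\in\fn_\omega$.
\end{lemm}

\begin{proof}
Write $\Lambda=\Lambda_\omega$. Both $\norm{\Lambda(m)}$ and $\norm{\Lambda(m^*)}=\norm{\Delta^{1/2}\Lambda(m)}$ are at most $\norm{(1+\Delta^{1/2})\Lambda(m)}$. By \eqref{eq:hyp2} and the Riesz theorem, there is $b\in L^2(N)$ with
\begin{equation}\label{eq:Riesz}
\omega(mu)-\omega(um)=\ang{(1+\Delta^{1/2})\Lambda(m),Jb}\qquad(m\in\fm_\omega).
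\end{equation}

Fix $a,c\in\cT$, put $m=a^*c$, and define
\[
f(z)=\omega(\sigma_z(m)u)=\ang{\Lambda(\sigma_z(c)u),\Lambda(\sigma_{\bar z}(a))},\qquad
k(z)=\ang{\Delta^{iz}\Lambda(m),Jb}.
\]
The maps $z\mapsto\sigma_z(c)$ and $z\mapsto\Lambda(\sigma_z(c))$ are entire and bounded on horizontal strips. By \eqref{eq:hyp1}, so is $z\mapsto\Lambda(\sigma_z(c)u)$. Hence $f$ and $k$ are entire and bounded on horizontal strips.

Using the last identity in \eqref{eq:Tomita} twice, we get
\[
\omega(ua^*c)=\omega(\sigma_i(c)ua^*)=\omega(\sigma_i(a^*)\sigma_i(c)u).
\]
In the same way, $\omega(u\sigma_z(m))=f(z+i)$ for all $z$. So \eqref{eq:Riesz}, applied to $\sigma_z(m)$, reads
\[
f(z)-f(z+i)=k(z)+k(z-i/2).
\]
Therefore $h(z)=f(z)-f(z+i/2)-k(z-i/2)$ satisfies $h(z+i/2)=-h(z)$. It follows that $h$ is a bounded entire function, hence constant, hence zero. In particular,
\[
f(0)=f(i/2)+k(-i/2).
\]

We compute the three terms. First, $f(0)=\ang{\Lambda(cu),\Lambda(a)}$. Next, by \eqref{eq:Tomita},
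\[
f(i/2)=\omega\bigl(\sigma_{i/2}(c)\,u\,\sigma_{-i/2}(a^*)\bigr)
=\ang{J\Lambda(a),u^*J\Lambda(c)}=\ang{\Lambda(c)\cdot u,\Lambda(a)}.
\]
Finally, $k(-i/2)=\ang{J\Lambda(c^*a),Jb}=\ang{cb,\Lambda(a)}$. Since $\Lambda(\cT)$ is dense, $\Lambda(cu)=\Lambda(c)\cdot u+cb$ for all $c\in\cT$. This extends to $\fn_\omega$ by the approximation property of $\cT$ and the closedness of $\Lambda$.
\end{proof}

For the rest of this subsection, $\cH$ is a separable bimodule in which $I\cH$ spans a dense subspace. Then $\cB$ acts non-degenerately on $\cK$. Its commutant $N$ is the commutant of $I$ on $\cH$, acting diagonally. Since $I$ is an ideal, $N$ commutes with each $t_s$. Let $u_s\in N$ be right multiplication by $s$. The $u_s$ generate a group with Property (T), and $u_s^*=u_{s^{-1}}$.

Given $v\in\cK^S$, let $\fn$ be the set of $x\in N$ for which there is a vector $\Lambda_v(x)\in\cK$ with
\[
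x(a\xi_v)=a\Lambda_v(x)\qquad\text{for all } a\in\cB.
\]
One should think of $\Lambda_v(x)$ as $x\xi_v$. It is unique by non-degeneracy. The set $\fn$ is a left ideal, $\Lambda_v(yx)=y\Lambda_v(x)$ for $y\in N$, and the graph of $\Lambda_v$ is closed for the weak operator topology on $N$ and the weak topology on $\cK$. Replacing $v$ by $v^\theta$ does not change $\fn$, and
\[
\Lambda_{v^\theta}(x)=\Lambda_v(x)+x\theta.
\]

By \eqref{eq:formal}, $xu_s(a\xi_v)=at_s\Lambda_v(x)-axv_s$ for $x\in\fn$. Hence $\fn u_s=\fn$, and
\begin{equation}\label{eq:translate}
\Lambda_v(xu_s)=t_s\Lambda_v(x)-xv_s.
\end{equation}
Applying this for $s$ and for $s^{-1}$, we find that for $x,y\in\fn$,
\begin{equation}\label{eq:defect}
\ang{\Lambda_v(yu_s),\Lambda_v(x)}-\ang{\Lambda_v(y),\Lambda_v(xu_s^*)}
=\ang{\Lambda_v(x^*y),v_{s^{-1}}}-\ang{v_s,\Lambda_v(y^*x)}.
\end{equation}

\begin{lemm}\label{lemm:invariant}
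For every $v\in\cH^S$ there is $\theta\in\cK$ such that
\[
\norm{\Lambda_{v^\theta}(xu_s)}=\norm{\Lambda_{v^\theta}(x)}\qquad(x\in\fn,\ s\in S).
\]
\end{lemm}

\begin{proof}
If the first column of $a\in\cB$ is zero, then $a\xi_v=0$. So $\Lambda_v$ takes values in the first summand of $\cK$. Choose $\theta_0=(0,\zeta_2,\zeta_3,\dots)\in\cK$ such that the $\zeta_j$ span a dense subspace of $\cH$. Then $\Lambda_{v^{\theta_0}}$ is injective. After replacing $v$ by $v^{\theta_0}\in\cK^S$, we may assume that $\Lambda=\Lambda_v$ is injective.

For $z\in N_+$, put $\omega(z)=\norm{\Lambda(z^{1/2})}^2$ if $z^{1/2}\in\fn$, and $\omega(z)=\infty$ otherwise. By polar decomposition, $\omega(x^*x)$ equals $\norm{\Lambda(x)}^2$ for $x\in\fn$, and it is infinite for $x\notin\fn$.

The function $\omega$ is additive. Indeed, if $z=z_1+z_2$, then $z_j^{1/2}=c_jz^{1/2}$ for some $c_j\in N$ such that $c_1^*c_1+c_2^*c_2$ is the support of $z$. Then $z^{1/2}=\sum_jc_j^*z_j^{1/2}$. So $z^{1/2}\in\fn$ if and only if both $z_j^{1/2}\in\fn$, and in that case $\omega(z_1)+\omega(z_2)=\sum_j\norm{c_j\Lambda(z^{1/2})}^2=\omega(z)$.

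It is also normal. Suppose that $z_j\uparrow z$ and $\omega(z_j)\le C$. Then $z_j^{1/2}\to z^{1/2}$ strongly, and the vectors $\Lambda(z_j^{1/2})$ have a weak cluster point of norm at most $C^{1/2}$. Since the graph of $\Lambda$ is closed, $\omega(z)\le C$.

The $\sigma$-weak closure of $\fn$ is $Nr$ for a projection $r$, and $r$ commutes with $u_s$ because $\fn u_s=\fn$. If $r=0$, there is nothing to prove. Otherwise, $\omega$ restricts to a faithful normal semifinite weight on $N_0=rNr$, with $\fn_\omega=r\fn$. The formula $W\Lambda_\omega(x)=\Lambda(x)$ defines an $N_0$-linear isometry $W\colon L^2(N_0)\to\cK$.

By \eqref{eq:translate} and \eqref{eq:defect}, each unitary $u_sr\in N_0$ satisfies \eqref{eq:hyp1} and \eqref{eq:hyp2}. So for $u=u_sr$, Lemma \ref{lemm:sqrt} gives a vector $\beta(u)\in L^2(N_0)$ with
\begin{equation}\label{eq:beta}
\Lambda_\omega(xu)\cdot u^*=\Lambda_\omega(x)+x\beta(u)\qquad(x\in\fn_\omega).
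\end{equation}
This identity determines $\beta(u)$, because $\fn_\omega$ is $\sigma$-weakly dense in $N_0$. If it holds for $u$ and $u'$, then it holds for $uu'$ with
\[
\beta(uu')=\beta(u)+u\beta(u')\cdot u^*.
\]
Thus $\beta$ is a cocycle on the group generated by the $u_sr$, which has Property (T). By Theorem \ref{thm:Delorme}, $\beta(u)=\zeta-u\zeta\cdot u^*$ for some $\zeta\in L^2(N_0)$. Now \eqref{eq:beta} becomes
\[
\bigl(\Lambda_\omega(xu)+xu\zeta\bigr)\cdot u^*=\Lambda_\omega(x)+x\zeta.
\]
Taking norms and putting $\theta=W\zeta$, we obtain the assertion for $x\in r\fn$. For general $x\in\fn$ we have $|x|\in r\fn$, and neither side of the assertion changes when $x$ is replaced by $|x|$.
\end{proof}

\subsection{From the invariant weight to a correction}\label{subsec:density}

The next proof uses the affiliated operator argument familiar from the theory of left Hilbert algebras \cite[Chapter VI]{Takesaki}.

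\begin{lemm}\label{lemm:density}
Let $\cH$ be as in \S\ref{subsec:invariant}. Suppose that $v\in\cK^S$ satisfies $\norm{\Lambda_v(xu_s)}=\norm{\Lambda_v(x)}$ for all $x\in\fn$ and $s\in S$. Then for every $s\in S$ and $a_0\in\cB$, the pair
\[
(w,w')=(v_s+a_0\xi_v,\ v_{s^{-1}}+a_0^*\xi_v)
\]
lies in the norm closure of $\{(a\xi_v,a^*\xi_v):a\in\cB^2\}$.
\end{lemm}

\begin{proof}
Write $\xi=\xi_v$ and $\Lambda=\Lambda_v$. We first record two properties of $(w,w')$. By polarization, the left side of \eqref{eq:defect} vanishes. Also, for $x,y\in\fn$,
\[
\ang{a_0\xi,y^*\Lambda(x)}=\ang{a_0\Lambda(y),\Lambda(x)}=\ang{x^*\Lambda(y),a_0^*\xi}.
\]
Together these give
\begin{equation}\label{eq:symmetric}
\ang{w,\Lambda(y^*x)}=\ang{\Lambda(x^*y),w'}\qquad(x,y\in\fn).
\end{equation}
Next, let $e\in N$ be the projection onto the closure of $\cB\xi$. Then $1-e\in\fn$ and $\Lambda(1-e)=0$. By hypothesis $\Lambda((1-e)u_s)=0$, so \eqref{eq:translate} gives $(1-e)v_s=0$. The same holds for $s^{-1}$. Hence $w,w'\in e\cK$.

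The pairs $(a\xi,a^*\xi)$ with $a\in\cB^2$ form a complex subspace of the direct sum of $e\cK$ and its conjugate. By the Hahn--Banach theorem, it suffices to consider $\alpha,\gamma\in e\cK$ with
\[
\ang{a\xi,\alpha}=\ang{\gamma,a^*\xi}\qquad(a\in\cB^2)
\]
and to prove that $\ang{w,\alpha}=\ang{\gamma,w'}$.

Taking $a=b^*c$, we get $\ang{c\gamma,b\xi}=\ang{c\xi,b\alpha}$ for all $b,c\in\cB$. Therefore $c\xi\mapsto c\gamma$ is a well-defined, densely defined and closable operator on $e\cK$. Its closure $X$ satisfies $X^*(b\xi)=b\alpha$. The graph of $X$ is invariant under the $*$-algebra $\cB$, so $X$ is affiliated with $eNe$.

Let $e_k$ and $e_k'$ be the spectral projections of $|X|$ and $|X^*|$ for the interval $[1/k,k]$, and put $z_k=Xe_k\in N$. Then $z_k$ extends $e_k'X$, and $z_k^*$ extends $e_kX^*$. So for $c\in\cB$,
\[
z_k(c\xi)=c\,e_k'\gamma,\qquad z_k^*(c\xi)=c\,e_k\alpha.
\]
This means that $z_k,z_k^*\in\fn$, with $\Lambda(z_k)=e_k'\gamma$ and $\Lambda(z_k^*)=e_k\alpha$. Moreover, $e_k\in Nz_k\subseteq\fn$. Applying \eqref{eq:symmetric} with $x=z_k^*$ and $y=e_k$, we obtain
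\[
\ang{w,e_k\alpha}=\ang{e_k'\gamma,w'}.
\]
The projections $e_k$ and $e_k'$ increase to the range projections of $X^*$ and $X$. By non-degeneracy, $\alpha$ lies in the closure of $\cB\alpha\subseteq\operatorname{ran}X^*$, and $\gamma$ lies in the closure of $\cB\gamma\subseteq\operatorname{ran}X$. Letting $k\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one}]
Let $\cH_1$ be the closed span of $I\cH$, and let $\cH_0=\cH_1^\perp$. Both are bimodules, and $I\cH_0=0$. The space $\cK$, the tuple $v$ and the vectors $a\xi_v$ split accordingly. Let $\theta$ be the sum of the vector given by Lemma \ref{lemm:flat} for $\cH_0$ and the vector given by Lemma \ref{lemm:invariant} for $\cH_1$.

By Lemma \ref{lemm:flat}, there are $a_s'\in I\subseteq\cB$, with $(a_s')^*=a'_{s^{-1}}$, such that the $\cH_0$-part of $v_s^\theta+a_s'\xi_{v^\theta}$ has norm less than $\delta/2$ for all $s\in S$. For each $s\in S_0$, apply Lemma \ref{lemm:density} to the $\cH_1$-part of $v^\theta$, with $a_0=a_s'$. This gives $a_s''\in\cB^2$ such that, with $a_s=a_s'-a_s''$ and $a_{s^{-1}}=a_s^*$, the $\cH_1$-part of $v_s^\theta+a_s\xi_{v^\theta}$ has norm less than $\delta/2$ for all $s\in S$. By \eqref{eq:formal}, elements of $\cB^2$ contribute nothing to the $\cH_0$-part.
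\end{proof}

\subsection{A universal correction}

To iterate, we need the corrected generators to be contractions.

\begin{lemm}\label{lemm:contraction}
For every $P\in\bM_n(A)$ there is $\widetilde P\in\bM_n(A)$ with $\norm{\widetilde P}\le1$ such that for every bimodule $\cH$, every $\eta\in\cH^n$ and every $g\in G$,
\[
\norm{\widetilde P\eta-\eta g}^2+\norm{\widetilde P^*\eta-\eta g^{-1}}^2
\le4\bigl(\norm{P\eta-\eta g}^2+\norm{P^*\eta-\eta g^{-1}}^2\bigr).
\]
\end{lemm}

\begin{proof}
Let $L=\max(1,\norm P)$, and put
\[
f(x)=\frac{2x}{1+x^2}\bigl(1-r(x)\bigr),\qquad
r(x)=\frac{(1-x^2)^2}{4}\Bigl(\frac{L^2-x^2}{L^2+1}\Bigr)^k.
\]
Since $r(\pm i)=1$, the function $f$ is an odd real polynomial. For large $k$ we have $0\le r(x)\le\min(1,|1-x|/2)$ on $[-L,L]$. Also,
\[
1-\frac{2x}{1+x^2}=\frac{(1-x)^2}{1+x^2}\le\frac32|1-x|.
\]
Hence $|f(x)|\le1$ and $|f(x)-1|\le2|x-1|$ on $[-L,L]$.

Let $Z=\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$. Because $f$ is odd, $f(Z)=\left(\begin{smallmatrix}0&\widetilde P\\ \widetilde P^*&0\end{smallmatrix}\right)$ for a contraction $\widetilde P\in\bM_n(A)$. The required inequality is $\norm{(f(Z)-1)\Xi}\le2\norm{(Z-1)\Xi}$ for $\Xi=(\eta g,\eta)$, and this holds by functional calculus.
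\end{proof}

\begin{prop}\label{prop:halve}
There are $n$, $K$ and contractions $P_s\in\bM_n(A)$, with $P_s^*=P_{s^{-1}}$, that have the following property. For every bimodule $\cH$ and every $\xi\in\cH$, there is $\xi'\in\cH^n$ with
\[
\norm{\xi'-(\xi,0,\dots,0)}\le K\err(\xi),\qquad
\sum_{s\in S}\norm{P_s\xi'-\xi's}^2\le\tfrac14\err(\xi)^2.
\]
\end{prop}

\begin{proof}
Let $\cC$ be the unital $\mathrm C^*$-algebra obtained from $\cC_0$ by taking the supremum of the norms in all bimodules. Its unital representations are exactly the bimodules.

Define a \emph{scheme} to consist of an integer $n$, a unit vector $e\in\bC^n$, matrices $P_s\in t_s1_n+\bM_n(I)$ with $P_s^*=P_{s^{-1}}$, and an $n\times S$ matrix $T$ over $\cC_0$. A scheme assigns to each tuple $v\in\cH^S$ the vectors
\[
w_s=\partial_v(P_se)+P_sTv-(Tv)s\in\cH^n,
\]
where $\partial_v$ is applied entrywise. The $w_s$ are obtained from $v$ by fixed matrices over $\cC_0$. So there is a positive $Y\in\bM_S(\cC)$, depending only on the scheme, such that
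\[
\sum_s\norm{w_s}^2=\ang{Yv,v}\qquad\text{for all } \cH \text{ and } v\in\cH^S.
\]

The set $\mathcal Y$ of all such $Y$ is convex. Indeed, given two schemes and $0<\mu<1$, take
\[
P_s=P_s^{(1)}\oplus P_s^{(2)},\qquad
e=\begin{pmatrix}\sqrt\mu\,e^{(1)}\\ \sqrt{1-\mu}\,e^{(2)}\end{pmatrix},\qquad
T=\begin{pmatrix}\sqrt\mu\,T^{(1)}\\ \sqrt{1-\mu}\,T^{(2)}\end{pmatrix}.
\]
This scheme has $Y=\mu Y^{(1)}+(1-\mu)Y^{(2)}$.

We claim that $\inf_{Y\in\mathcal Y}\varphi(Y)=0$ for every state $\varphi$ on $\bM_S(\cC)$. By the GNS construction, $\varphi=\ang{\,\cdot\,v,v}$ for a tuple $v$ that generates a bimodule $\cH$, which is then separable. Take $\theta$ and $a_s$ from Proposition \ref{prop:one}, with $a_s\in\bM_n(I)$. Let $P_s=t_s1_n+a_s$, let $e$ be the first basis vector, and let $\theta'\in\cH^n$ consist of the first $n$ coordinates of $\theta$. Then $\partial_v(P_se)+P_s\theta'-\theta's$ consists of the first $n$ coordinates of $v_s^\theta+a_s\xi_{v^\theta}$, so its norm is less than $\delta$. Since $v$ generates $\cH$, we can approximate $\theta'$ by vectors of the form $Tv$. This proves the claim.

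By compactness of the state space, there are $Y_1,\dots,Y_k\in\mathcal Y$ such that the compact convex set of all vectors $(\varphi(Y_1),\dots,\varphi(Y_k))$ is disjoint from $[1/16,\infty)^k$. A separating functional has nonnegative coefficients, so it gives a convex combination $Y$ of the $Y_j$ with $\norm Y\le1/16$. Fix a scheme with this $Y$. After conjugating by a scalar unitary matrix, we may assume that $e$ is the first basis vector.

Now let $\xi\in\cH$, and put $v_s=t_s\xi-\xi s$ and $\xi'=e\xi+Tv$. Then $\partial_v(P_se)=P_se\xi-e\xi s$, so $w_s=P_s\xi'-\xi's$. Thus
\[
\norm{\xi'-e\xi}\le\norm T\err(\xi),\qquad
\sum_s\norm{P_s\xi'-\xi's}^2\le\tfrac1{16}\err(\xi)^2.
\]
Finally, for $s\in S_0$, replace $P_s$ and $P_{s^{-1}}$ by the contractions $\widetilde P_s$ and $\widetilde P_s^*$ of Lemma \ref{lemm:contraction}.
\end{proof}

\subsection{Iteration of the estimates}

\begin{proof}[Proof of Theorem \ref{thm:correction}]
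Let $n$, $K$ and $P_s$ be as in Proposition \ref{prop:halve}, and let $D\ge2$ bound the degrees of the entries of the $P_s$. Let $\Phi\colon A\to\bM_n(A)$ be the unital $*$-homomorphism with $\Phi(t_s)=P_s$. Applying it entrywise $k$ times gives $\Phi^k\colon A\to\bM_{n^k}(A)$. Each $\Phi^k(t_s)$ is a contraction whose entries have degree at most $D^k$. In particular, if $\cH$ is a bimodule, then $\cH^{n^k}$ is a bimodule with the left action given by $\Phi^k$.

Let $\xi_0=\xi\in\cH$ and $\varepsilon=\err(\xi)$. Repeated application of Proposition \ref{prop:halve} gives $\xi_k\in\cH^{n^k}$ with
\[
\err(\xi_k)\le2^{-k}\varepsilon,\qquad
\norm{\xi_k-(\xi,0,\dots,0)}\le\sum_{j<k}K2^{-j}\varepsilon\le2K\varepsilon.
\]

Put $p_1=1$. For $g\ne1$, write $g=s_1\cdots s_m$ with $m=|g|$, and let $k=\lceil\log_2m\rceil$. Let $p_g$ be the upper left entry of the contraction $Q=\Phi^k(t_{s_1}\cdots t_{s_m})$. Then
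\[
\norm{p_g}\le1,\qquad\deg p_g\le mD^k\le D\,|g|^{1+\log_2D}.
\]
By telescoping, $\norm{Q\xi_k-\xi_kg}\le m2^{-k}\varepsilon\le\varepsilon$. Replacing $\xi_k$ by $(\xi,0,\dots,0)$ and taking the first coordinate, we obtain
\[
\norm{p_g\xi-\xi g}\le(1+4K)\varepsilon\le(1+4K)|S|^{1/2}\max_s\norm{t_s\xi-\xi s}.
\]
This proves \eqref{eq:main}.

Conversely, suppose that a finitely generated group $G$ admits polynomials satisfying \eqref{eq:main}. Taking $\cH=\ell^2(G)$ and $\xi=\delta_1$ shows that $q(p_g)=g$. For a unitary representation $\pi$, let $t_s$ act as $\pi(s)$, and let the right action be trivial. Then \eqref{eq:main} says that
\[
\sup_{g\in G}\norm{\pi(g)\xi-\xi}\le C\max_s\norm{\pi(s)\xi-\xi}.
\]
If $\xi$ is a unit vector and the right side is less than $1$, then the vector of least norm in the closed convex hull of $\pi(G)\xi$ is nonzero and invariant. So $G$ has Property (T).
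\end{proof}

\section{Connections to rapid decay and lattices}\label{sec:RD}

In this section we use Theorem \ref{thm:correction} to bound the distortion of length under an embedding (\S\ref{subsec:distortion}). We then transfer estimates for convolution operators (\S\ref{subsec:RD}) and apply the result to lattices (\S\ref{subsec:lattices}).

\subsection{Distortion of length}\label{subsec:distortion}

Let $H$ be a finitely generated group and $M=\bM_m(L(H))$. We give $M$ the trace $\Tr=\Tr_m\otimes\tau$, where $\Tr_m$ is unnormalized, and we use the corresponding norm $\norm{\cdot}_2$. Let $\Pi_R$ be the orthogonal projection of $L^2(M)$ onto the matrices whose entries are supported in the ball $B_R\subseteq H$.

\begin{lemm}\label{lemm:distortion}
Let $G$ have Property (T), and let $\kappa$ be as in Theorem \ref{thm:correction}. Let $p\in M$ be a projection, and let $u$ be a homomorphism from $G$ to the unitary group of $pMp$. For every $\delta>0$ there is $C'$ such that
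\[
\norm{u_g-\Pi_{C'n^\kappa}u_g}_2\le\delta\qquad\text{whenever } n\ge1 \text{ and } |g|\le n.
\]
\end{lemm}

\begin{proof}
Put $\tilde u_g=u_g+(1-p)$, and let $C$ be as in Theorem \ref{thm:correction}. By the Kaplansky density theorem, there are contractions $y_s\in\bM_m(\bC[H])$ with $y_s^*=y_{s^{-1}}$ and $\norm{y_s-\tilde u_s}_2\le\delta/2C$. Choose $y_0\in\bM_m(\bC[H])$ with $\norm{y_0-(1-p)}_2\le\delta/2$. All these elements are supported in some ball $B_{R_0}$. By \eqref{eq:tracial}, the element $p_g(y)-y_0$ is within $\delta$ of $u_g$. It is supported in the ball of radius $R_0\max(1,C|g|^\kappa)$.
\end{proof}

\subsection{Rapid decay from Theorem \ref{thm:correction}}\label{subsec:RD}

Lemma \ref{lemm:distortion} controls each $u_g$ separately, but not linear combinations of many of them. To get around this, we pass to $u_g\otimes\overline{u_g}$, where every matrix coefficient that we need is nonnegative. Here $x\mapsto\bar x$ is complex conjugation of all Fourier coefficients. It is an antilinear $*$-automorphism of $M$ that commutes with $\Pi_R$, and $\Tr(\bar x)=\overline{\Tr(x)}$.

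\begin{lemm}\label{lemm:product}
If $X\in M\otimes M$ lies in the range of $\Pi_R\otimes\Pi_R$, then $\norm X\le\rho_H(R)^2\norm X_2$.
\end{lemm}

\begin{proof}
For arbitrary bounded operators $X_h$, $h\in B_R$, the triangle inequality gives
\[
\norm[\Big]{\sum_h\lambda(h)\otimes X_h}\le\norm[\Big]{\sum_h\norm{X_h}\lambda(h)}
\le\rho_H(R)\Bigl(\sum_h\norm{X_h}^2\Bigr)^{1/2}.
\]
Apply this in each of the two copies of $H$. Then use that the operator norm of a scalar matrix is at most its unnormalized Hilbert--Schmidt norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RD}]
Let $u_g\in pMp$ be the image of $\lambda(g)$ under the embedding, and put $t=\Tr(p)$. The $u_g$ are orthogonal, with $\norm{u_g}_2^2=t$. For a finitely supported function $f$ on $G$, put
\[
U(f)=\sum_gf(g)\,u_g\otimes\overline{u_g}\in M\otimes M.
\]
Then $\norm{U(f)}_2=t\norm f_2$.

Let $C'$ be given by Lemma \ref{lemm:distortion} for $\delta=(t/2)^{1/2}$. Fix $n\ge1$, and put $R=C'n^\kappa$ and $z_g=\Pi_Ru_g$. For $|g|\le n$ we have
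\[
\Tr(u_g^*z_g)=\norm{z_g}_2^2\ge t/2.
\]

Let $f,\phi,\psi$ be nonnegative finitely supported functions on $G$, with $f$ supported in the ball of radius $n$. Put
\[
X=(\Pi_R\otimes\Pi_R)U(f)=\sum_gf(g)\,z_g\otimes\overline{z_g}.
\]
By Lemma \ref{lemm:product}, $\norm X\le t\rho_H(R)^2\norm f_2$, and so
\[
|\ang{XU(\phi),U(\psi)}|\le t^3\rho_H(R)^2\norm f_2\norm\phi_2\norm\psi_2.
\]
On the other hand,
\[
\ang{XU(\phi),U(\psi)}=\sum_{g,h,k\in G}f(g)\phi(h)\psi(k)\,|\Tr(u_k^*z_gu_h)|^2.
\]
Every term is nonnegative. When $k=gh$, we have $\Tr(u_k^*z_gu_h)=\Tr(u_g^*z_g)$. Keeping only these terms, we get
\[
\ang{XU(\phi),U(\psi)}\ge\frac{t^2}4\ang{f*\phi,\psi}.
\]
Hence $\ang{f*\phi,\psi}\le4t\rho_H(R)^2\norm f_2\norm\phi_2\norm\psi_2$. The same bound for complex functions follows by taking absolute values. Therefore
\[
\rho_G(n)\le4t\,\rho_H(C'n^\kappa)^2.\qedhere
\]
\end{proof}

\subsection{Cocompactness of lattices from Theorem \ref{thm:RD}}\label{subsec:lattices}

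\begin{proof}[Proof of Corollary \ref{cor:lattices}]
The lattice $\Gamma$ has Property (T) \cite[Chapter 1]{BHV}. By a theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}, it contains an element $\gamma$ of infinite order with $|\gamma^j|=O(\log j)$. The element $f=\sum_{j<k}\gamma^j$ has $\norm{\lambda(f)}=k$ and $\norm f_2=k^{1/2}$, and it is supported in a ball of radius $O(\log k)$. Thus $\rho_\Gamma(n)\ge e^{cn}$ for some $c>0$ and all large $n$. The first assertion now follows from Theorem \ref{thm:RD}.

The four Lie groups in the second assertion are simple, with finite center and real rank $2$. Their cocompact lattices have rapid decay by \cite{Lafforgue,Chatterji}, so the second assertion follows from the first.
\end{proof}

\noindent\textbf{Remark.}
The proof shows more precisely that if $L(\Gamma)$ embeds into an amplification of $L(H)$, then $\rho_H(n)\ge\exp(c'n^{1/\kappa})$ for some $c'>0$ and all large $n$. The restriction to four Lie groups enters only through \cite{Lafforgue,Chatterji}. The second assertion of Corollary \ref{cor:lattices} holds for any Lie group as in the first assertion whose cocompact lattices $\Lambda$ satisfy $\log\rho_\Lambda(n)\le n^{o(1)}$. This is a weak form of Valette's conjecture, and we do not prove it here.

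\begin{thebibliography}{99}

\bibitem{AY}
H.~Araki and S.~Yamagami, An inequality for Hilbert--Schmidt norm. \emph{Comm. Math. Phys.} \textbf{81} (1981), 89--96.

\bibitem{BHV}
B.~Bekka, P.~de la Harpe, and A.~Valette, \emph{Kazhdan's property (T)}. New Mathematical Monographs 11, Cambridge University Press, 2008.

\bibitem{Chatterji}
I.~Chatterji, Property (RD) for cocompact lattices in a finite product of rank one Lie groups with some rank two Lie groups. \emph{Geom. Dedicata} \textbf{96} (2003), 161--177.

\bibitem{ChatterjiSurvey}
I.~Chatterji, Introduction to the rapid decay property. In \emph{Around Langlands correspondences}, Contemp. Math. 691, Amer. Math. Soc., 2017.

\bibitem{CIOS}
I.~Chifan, A.~Ioana, D.~Osin, and B.~Sun, Wreath-like products of groups and their von Neumann algebras I: $\mathrm W^*$-superrigidity. \emph{Ann. of Math. (2)} \textbf{198} (2023), 1261--1303.

\bibitem{ConnesJones}
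A.~Connes and V.~Jones, Property T for von Neumann algebras. \emph{Bull. London Math. Soc.} \textbf{17} (1985), 57--62.

\bibitem{CH}
M.~Cowling and U.~Haagerup, Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one. \emph{Invent. Math.} \textbf{96} (1989), 507--549.

\bibitem{Dykema}
K.~Dykema, Free products of hyperfinite von Neumann algebras and free dimension. \emph{Duke Math. J.} \textbf{69} (1993), 97--119.

\bibitem{Haagerup}
U.~Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property. \emph{Invent. Math.} \textbf{50} (1979), 279--293.

\bibitem{HJKE-T}
B.~Hayes, D.~Jekel, and S.~Kunnawalkam Elayavalli, Property (T) and strong 1-boundedness for von Neumann algebras. arXiv:2107.03278.

\bibitem{HJKE}
B.~Hayes, D.~Jekel, and S.~Kunnawalkam Elayavalli, Vanishing first cohomology and strong 1-boundedness for von Neumann algebras. \emph{J. Noncommut. Geom.} \textbf{18} (2024).

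\bibitem{Jolissaint}
P.~Jolissaint, Rapidly decreasing functions in reduced $C^*$-algebras of groups. \emph{Trans. Amer. Math. Soc.} \textbf{317} (1990), 167--196.

\bibitem{Jung}
K.~Jung, The rank theorem and $L^2$-invariants in free entropy: global upper bounds. arXiv:1602.04726.

\bibitem{Kun}
G.~Kun, On sofic approximations of Property (T) groups. arXiv:1606.04471.

\bibitem{Lafforgue}
V.~Lafforgue, A proof of property (RD) for cocompact lattices of $\mathrm{SL}(3,\mathbb R)$ and $\mathrm{SL}(3,\mathbb C)$. \emph{J. Lie Theory} \textbf{10} (2000), 255--267.

\bibitem{LMR}
A.~Lubotzky, S.~Mozes, and M.~S. Raghunathan, The word and Riemannian metrics on lattices of semisimple groups. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{91} (2000), 5--53.

\bibitem{OpenAI}
OpenAI, An isomorphism of the free group factors. Preprint, 2026, github.com/openai/math.

\bibitem{Popa}
S.~Popa, Correspondences. INCREST preprint, 1986.

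\bibitem{RRS}
J.~Ramagge, G.~Robertson, and T.~Steger, A Haagerup inequality for $\widetilde A_1\times\widetilde A_1$ and $\widetilde A_2$ buildings. \emph{Geom. Funct. Anal.} \textbf{8} (1998), 702--731.

\bibitem{Shl21}
D.~Shlyakhtenko, Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly 1-bounded. \emph{J. Operator Theory} \textbf{85} (2021), 217--228.

\bibitem{Shl26}
D.~Shlyakhtenko, Vanishing of the first $L^2$-Betti number and $W^*$-equivalence. arXiv:2612.45955.

\bibitem{Takesaki}
M.~Takesaki, \emph{Theory of operator algebras II}. Encyclopaedia of Mathematical Sciences 125, Springer, 2003.

\bibitem{Uhlmann}
A.~Uhlmann, The ``transition probability'' in the state space of a $*$-algebra. \emph{Rep. Math. Phys.} \textbf{9} (1976), 273--279.

\bibitem{Zhou}
S.~Zhou, ICC property (T) groups without $\mathrm W^*$-superrigidity. arXiv:2608.02327.

\end{thebibliography}

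\end{document}
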